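\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}{Corollary}

\newcommand\zz{\mathbb{Z}}
\newcommand\qq{\mathbb{Q}}
\newcommand\rr{\mathbb{R}}
\newcommand\cc{\mathbb{C}}
\newcommand\oo{\mathcal{O}}
\newcommand\ga{\mathfrak{a}}
\newcommand\gb{\mathfrak{b}}
\newcommand\gd{\mathfrak{d}}
\newcommand\gf{\mathfrak{f}}
\newcommand\gp{\mathfrak{p}}
\newcommand\N{\mathrm{N}}
\newcommand\LL{\mathcal{L}}
\newcommand\TT{\mathcal{T}}
\newcommand\SL{\mathrm{SL}}
\newcommand\GL{\mathrm{GL}}
\newcommand\Sp{\mathrm{Sp}}
\newcommand\HT{\mathrm{HT}}
\newcommand\Log{\mathrm{Log}}
\newcommand\pol{\mathrm{pol}}
\newcommand\rel{\mathrm{rel}}
\newcommand\sm{\mathrm{sm}}
\DeclareMathOperator{\Hom}{Hom}
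\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}
\setcounter{tocdepth}{2}

\begin{center}
\large Denominators of Eisenstein classes for Hilbert and Siegel modular groups

\medskip \textit{Harder's problem over totally real fields}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}\textbf{Abstract:}\end{center}
Harder conjectured that the denominators of Eisenstein cohomology classes are given by special values of $L$-functions. We prove this for the class of the Hilbert Eisenstein series of parallel weight $k\geq 3$ attached to a ray class character $\chi$ of an arbitrary totally real field of degree $d$: its denominator is exactly the numerator of $2^{-d}L(\chi,1-k)$. No prime is excluded, and nothing is assumed about class numbers, torsion in cohomology or Iwasawa invariants. For the lower bound, we show that the Hodge--Tate map sends integral cohomology classes to modular forms with integral Fourier coefficients. This also gives a lower bound for Siegel Eisenstein series of every degree. For the upper bound, we smooth the Eisenstein class and show that the denominator introduced by the smoothing can be read off at the cusp.

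\tableofcontents

\section{Introduction}

The subject of this paper is the arithmetic of the periods of Eisenstein series. The basic example is the series of even weight $k\geq 4$ for $\SL_2(\zz)$:
$$G_k(z)=\frac{\zeta(1-k)}{2}+\sum_{\nu\geq 1}\sigma_{k-1}(\nu)e^{2i\pi\nu z}.$$
Its periods are the numbers
$$\sum_j\int_{z_0}^{\gamma_jz_0}G_k(z)P_j(z,1)\,dz$$
attached to the $1$-cycles of $\SL_2(\zz)$ whose coefficients $P_j\in\zz[x,y]$ are homogeneous of degree $k-2$. They are rational. The cycle formed by $z\mapsto z+1$ and $y^{k-2}$ gives the constant term, and a theorem of Harder determines the group generated by all of them:
\begin{equation}\label{harder}
\langle\text{periods of }G_k\rangle=\zz+\zz\,\frac{\zeta(1-k)}{2}
\end{equation}
(see [\cite{HarderBook}, Theorem 5.1.2], and \cite{BS} for a detailed proof and the earlier history). In other words, the cohomology class of the Eisenstein series with constant term $1$ has as its denominator the numerator of $\zeta(1-k)$. In weight $12$ this denominator is $691$. Bekki and Sakamoto \cite{BS} deduced from \eqref{harder} Duke's conjecture on higher Rademacher symbols.

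Harder conjectured that, for any arithmetic group, the denominators of Eisenstein classes are governed in the same way by $L$-values (see \cite{HarderCan}). For $\GL_2$ over imaginary quadratic fields, Berger \cite{Berger} proved a lower bound in many cases and Branchereau \cite{Branchereau} an upper bound. Over totally real fields the question was studied in the thesis of Maennel \cite{Maennel}, which we know only through the references to it in \cite{BS} and \cite{Berger}. Beilinson, Kings and Levin \cite{BKL} and Graf \cite{Graf} used the topological polylogarithm to construct integral multiples of the Eisenstein classes. In weight $2$, Hirano \cite{Hirano} proved that certain Eisenstein classes are integral and non-zero modulo $p$. He assumes that the narrow class number is one, that $p$ is large and unramified, that certain Iwasawa $\mu$-invariants vanish and that certain cohomology groups have no torsion.

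The usual way to bound a denominator from below is to integrate along a modular symbol. One obtains a product of two $L$-values, and one must then find a twist for which this product is a unit. The required non-vanishing modulo $p$ is not known over a general totally real field. Our goal is to prove the analogue of \eqref{harder} over every totally real field by a method which avoids it.

We now fix the notation for our main theorem. Let $F$ be a totally real field of degree $d$, with ring of integers $\oo$ and different $\gd$. Write $\N$ for the norm and $e(z)=\exp(2i\pi\,\mathrm{Tr}\,z)$. Fix an integer $k\geq 3$, a non-zero ideal $\gf\subset\oo$ and a narrow ray class character $\chi$ modulo $\gf$ such that $\chi((a))=\sgn(\N a)^k$ for $a\equiv1 \bmod\gf$. We do not assume that $\chi$ is primitive, and we put $\chi(\gb)=0$ if $\gb$ is not prime to $\gf$. Let $L=\gd^{-1}\oplus\oo$, whose elements are column vectors $(x,y)$, and
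$$\Gamma_1(\gf)=\{\gamma\in\SL(L)\mid \gamma_{21}\in\gf\gd,\ \gamma_{22}\equiv1\bmod\gf\}.$$
The Hilbert Eisenstein series of weight $k$ for this group attached to $\chi$ is
$$G_\chi(z)=\LL+\sum_{\nu\in\oo,\ \nu\gg0}\ \sum_{\gb\mid\nu}\chi(\gb)\,\N\gb^{k-1}\,e(\nu z),\qquad \LL=2^{-d}L(\chi,1-k)\neq0.$$
Let $M$ be the lattice of polynomial functions on $F^2$ which are homogeneous of degree $k-2$ at each real place and take integer values on $L$. It contains $P_0=\N(y)^{k-2}$. For a modular form $f$ of weight $k$ on a congruence subgroup $\Gamma\subset\SL(L)$, the differential form
$$P\longmapsto f(z)P(z,1)\,dz$$
defines a class $[f]$ in the group cohomology $H^d(\Gamma,\Hom(M,\cc))$. Here $dz$ is the multiple of $dz_1\wedge\dots\wedge dz_d$ for which the lattice of translations in $\Gamma$ has covolume $1$. The \emph{periods} of $f$ are the values of $[f]$ on $H_d(\Gamma,M)$. The periods of $G_\chi$ lie in $\qq(\chi)$ by \cite{Harder87}. The class $\mathrm{Eis}_\chi=[G_\chi]/\LL$ is the Eisenstein class, normalised to have period $1$ at the cusp $\infty$. Its \emph{denominator} is the ideal of those $\delta\in\zz[\chi]$ for which $\delta\,\mathrm{Eis}_\chi$ has integral periods. We prove:

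\begin{theorem}\label{main}
For all $F$, $\gf$, $\chi$ and $k\geq3$ as above, the periods of $G_\chi$ for $\Gamma_1(\gf)$ generate the fractional ideal $(1,\LL)$ of $\qq(\chi)$. Equivalently, the denominator of $\mathrm{Eis}_\chi$ is the numerator of the ideal $\bigl(2^{-d}L(\chi,1-k)\bigr)$. The same holds if $M$ is replaced by any $\Gamma_1(\gf)$-stable sublattice containing $P_0$.
\end{theorem}

Taking $\gf=\oo$ and $\chi=1$ gives:

\begin{corollary}
For every totally real field $F$ and every even $k\geq4$, the denominator of the Eisenstein class of weight $k$ of $\SL(\gd^{-1}\oplus\oo)$ is the numerator of $2^{-d}\zeta_F(1-k)$.
\end{corollary}

For $F=\qq$ we recover \eqref{harder}, with a new proof. For $F=\qq(\sqrt5)$ one has $\zeta_F(-5)=67/630$ and $\zeta_F(-7)=361/120$, so the denominators in weights $6$ and $8$ are $67$ and $19^2$. We do not treat weight $2$, or the Eisenstein classes of degree greater than $d$.

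The proof has two independent halves. In both we fix a prime $p$ and an isomorphism $\cc\simeq\cc_p$, and we call a complex number \emph{$p$-integral} if it lies in $\oo_{\cc_p}$. The first half is a $q$-expansion principle for periods. It also applies to Siegel modular groups, with the coefficient system described in section \ref{secforms}.

\begin{theorem}\label{lower}
\begin{itemize}
\item[$(\mathrm{i})$] Let $E$ be any Eisenstein series of weight $k\geq3$ for a congruence subgroup $\Gamma\subset\SL(L)$, and let $M'\subset M$ be a $\Gamma$-stable lattice containing $P_0$. If $[E]$ takes $p$-integral values on $H_d(\Gamma,M')$, then the Fourier coefficients of $E$ at $\infty$ are $p$-integral.
\item[$(\mathrm{ii})$] Let $E^{(n)}_k$ be the Siegel Eisenstein series of even weight $k>n+1$ for $\Sp_{2n}(\zz)$, with constant term $1$, and let $\delta\in\cc$. If the class of $\delta E^{(n)}_k$ is $p$-integral, then the Fourier coefficients of $\delta E_k^{(n)}$ are $p$-integral.
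\end{itemize}
\end{theorem}

The model for this statement is weight $2$ over $\qq$, where an Eisenstein series with integral periods is the logarithmic derivative of a modular unit (see \cite{Stevens}). We replace the logarithmic derivative by the Hodge--Tate map, that is, by the $p$-adic Eichler--Shimura map of Faltings \cite{Faltings}. For modular curves its integral properties on the ordinary part were studied by Ohta \cite{Ohta}. Sangiovanni Vincentelli and Skinner have used $p$-adic Hodge theory in the opposite direction, to obtain integral classes from Eisenstein series (see \cite{Sharifi}).

The second half is the converse for $G_\chi$.

\begin{theorem}\label{upper}
Let $\delta\in\qq(\chi)$. If $\delta$ and $\delta\LL$ are $p$-integral, then the periods of $\delta G_\chi$ are $p$-integral.
\end{theorem}

Here we use a smoothing operation of the kind introduced by Cassou-Nogu\`es \cite{CN} for zeta values and by Charollois and Dasgupta \cite{CD} for Eisenstein cocycles. We take it in the form given in \cite{BKL}, and we lower the degree by a cap product with the units, as in \cite{Graf}. Smoothing gives integrality only after multiplication by a factor $w$. The new point is that the smoothed class, reduced modulo $w$, comes from a congruence quotient. A contraction argument going back to Hida \cite{Hida} then shows that it is controlled by its period at $\infty$, and this removes the factor $w$.

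In section \ref{secq} we prove Theorem \ref{lower}. In section \ref{secsmooth} we prove Theorem \ref{upper}, and at the end of that section we deduce Theorem \ref{main}. Section \ref{secsiegel} contains the explicit consequences for Siegel modular groups.

\section{The $q$-expansion principle for periods}\label{secq}

We first set up a notation covering Hilbert and Siegel modular forms, and then prove Theorem \ref{lower} in five steps.

\subsection{Modular forms and their cohomology classes}\label{secforms}

In this section either $n=1$ or $F=\qq$. Let $\Gamma$ be a congruence subgroup of the symplectic group of $L_n=(\gd^{-1})^n\oplus\oo^n$. It acts on a product of $d$ Siegel half-spaces of degree $n$, of total dimension $m=dn(n+1)/2$. Let $k>n+1$ and $\kappa=k-n-1$.

A point $z$ defines the abelian variety $A_z=\cc^{dn}/\{x-zy\mid (x,y)\in L_n\}$. Let $\omega_z\subset\bigwedge^{dn}L_n^\vee\otimes\cc$ be its line of holomorphic forms of top degree. The lines $\omega_z^{\otimes\kappa}$ span the complexification of an irreducible rational representation
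$$V\subset\bigl(\textstyle\bigwedge^{dn}L_n^\vee\otimes\qq\bigr)^{\otimes\kappa}.$$
Let $\ell:V\to\qq$ be evaluation on the $\kappa$-th power of a generator of $\bigwedge^{dn}L_\infty$, where $L_\infty\subset L_n$ is defined by $y=0$. Let $v(z)$ be the generator of $\omega_z^{\otimes \kappa}$ with $\ell(v(z))=1$. When $n=1$, we identify $V$ with $\Hom(M,\qq)$ in such a way that $\ell$ is evaluation at $P_0$. Then $v(z)$ is the functional $P\mapsto P(z,1)$.

Let $\Lambda$ be the lattice of translations in $\Gamma$, and normalise $dz$ so that $\Lambda$ has covolume $1$. We identify a form $f\in M_k(\Gamma)$ with the invariant differential form $f(z)v(z)dz$, and we write $[f]\in H^m(\Gamma,V\otimes\cc)$ for its class. The functional $\ell$ is invariant under $\Lambda$, so every class $\xi$ has a \emph{boundary period}
$$b(\xi)=\int_{\Lambda_\rr/\Lambda}\ell(\xi).$$
Clearly $b([f])$ is the constant term $a_f(0)$. Boundary periods at the other cusps are defined by conjugation.

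\begin{definition}
Fix a $\Gamma$-stable lattice $V_\zz\subset V$ with $\ell(V_\zz)\subset\zz$. A class is $p$-integral if it lies in the image of $H^m(\Gamma,V_\zz)\otimes\oo_{\cc_p}$.
\end{definition}

By the universal coefficient theorem, a class is $p$-integral if and only if its values on $H_m(\Gamma,\Hom(V_\zz,\zz))$ are.

Suppose that $n=1$. Let $\varpi$ be a totally positive prime element of $\oo$ which is congruent to $1$ modulo the level of $\Gamma$. The Hecke operator $T_\varpi$ is the sum of the actions of $\N\varpi+1$ matrices of determinant $\varpi$, which may be taken congruent to $1$ modulo the level. It acts on Eisenstein series by the scalar $1+\N\varpi^{k-1}$. We will use the following standard fact.

\begin{lemma}\label{hecke}
Let $n=1$ and let $\N\varpi$ be large. A modular form, or a class in $H^d(\Gamma,V\otimes\cc)$, is zero if $T_\varpi$ acts on it by $1+\N\varpi^{k-1}$ and its boundary periods vanish at all cusps.
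\end{lemma}

\begin{proof}
For $0<j<d$, the cohomology $H^j(\Lambda,V\otimes\cc)$ is a sum of lines on which the units act by characters of infinite order. The unit group has rank $d-1$. Hence the degree $d$ cohomology of a boundary component embeds in the line $H^d(\Lambda,V\otimes\cc)$, and is detected by the boundary period (see [\cite{Harder87}, \S2]). Our form is therefore cuspidal, and our class is interior. On cusp forms, and on square-integrable harmonic forms, $T_\varpi$ is $\N\varpi^{k/2-1}$ times a sum of $\N\varpi+1$ isometries. Since $k\geq3$, we have $(\N\varpi+1)\N\varpi^{k/2-1}<\N\varpi^{k-1}$ when $\N\varpi$ is large.
\end{proof}

\subsection{Proof of the $q$-expansion principle}

Theorem \ref{lower} will follow from the next proposition, in which $\cc$ and $\cc_p$ are identified.

\begin{proposition}\label{propHT}
There are linear maps $\HT:H^m(\Gamma,V\otimes\cc)\to M_k(\Gamma)$ with the following properties.
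\begin{itemize}
\item[$(\mathrm{i})$] They commute with change of level and with the action of symplectic similitudes with totally positive multiplier, hence with Hecke operators.
\item[$(\mathrm{ii})$] The constant term of $\HT(\xi)$ is $b(\xi)$.
\item[$(\mathrm{iii})$] If $\xi$ is $p$-integral, then the Fourier coefficients of $\HT(\xi)$ are $p$-integral.
\end{itemize}
\end{proposition}

The proof is organised as follows.
\begin{itemize}
\item \underline{Step 1:} we construct $\HT(\xi)$ as a rigid analytic modular form.
\item \underline{Step 2:} we describe it on the unit polydisc at the cusp, where it depends only on $\ell(\xi)$.
\item \underline{Step 3:} we bound it on tori of radius close to $1$, which gives (iii).
\item \underline{Step 4:} we compute it on tori of radius close to $0$, which gives (ii).
\item \underline{Step 5:} we show that it is a classical modular form and conclude.
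\end{itemize}

By linearity we may assume that $\xi\in H^m(\Gamma,V_\zz)$. We may also assume that $\Gamma$ is neat. Indeed, intersecting $\Gamma$ with the principal congruence subgroup of a prime level $l\geq 3$, $l\neq p$, multiplies $dz$ by a power of $l$, and (i) shows that the resulting form is invariant under the original group.

\subsubsection{Construction of the map}

Let $X$ be the modular variety of level $\Gamma$ over $\cc_p$, let $\pi:A\to X$ be its abelian scheme, and let $\omega$ be the determinant of the Hodge bundle. These objects are defined over a number field. We trivialise Tate twists by the roots of unity $e^{2i\pi/p^r}$. We use two results of $p$-adic Hodge theory.
\begin{itemize}
\item[(a)] For a smooth rigid space over $\cc_p$, let $\mu$ be the projection from the pro-\'etale site to the \'etale site. There are functorial isomorphisms $R^j\mu_*\widehat\oo\simeq\Omega^j$. They send the cup product $\{f_1,\dots,f_j\}$ of the Kummer classes of $j$ units to $\dlog f_1\wedge\dots\wedge\dlog f_j$ [\cite{Survey}, Proposition 3.23 and Lemma 3.24].
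\item[(b)] On the pro-\'etale site of $X^{\mathrm{an}}$ there is a functorial map
$$R^1\pi_*\zz_p\otimes\widehat\oo\longrightarrow\pi_*\Omega^1_{A/X}\otimes\widehat\oo,$$
which on each fibre is induced by (a) [\cite{CS}, \S2.2].
\end{itemize}
Taking exterior and tensor powers in (b) gives a map $h:V\otimes\widehat\oo\to\omega^\kappa\otimes\widehat\oo$. By the comparison of Betti and \'etale cohomology, $\xi$ defines a pro-\'etale class with coefficients in $V_\zz\otimes\zz_p$. We define $\HT(\xi)$ to be its image under
$$H^m(X^{\mathrm{an}}_{\text{pro\'et}},V_\zz\otimes\zz_p)\xrightarrow{\ h\ }H^m(X^{\mathrm{an}}_{\text{pro\'et}},\omega^\kappa\otimes\widehat\oo)\longrightarrow H^0(X^{\mathrm{an}},\omega^\kappa\otimes\Omega^m).$$
This construction commutes with pull-back and with isogenies, as does $f\mapsto[f]$. Similitudes act through isomorphisms of modular varieties and quasi-isogenies of their abelian schemes. This proves (i).

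\subsubsection{The polydisc at the cusp}

Choose a smooth toroidal compactification $\overline X$ and a zero-dimensional stratum $x_0$ above the cusp $\infty$. It corresponds to a basis $\nu_1,\dots,\nu_m$ of the dual lattice $\Lambda^\vee$ such that every positive semi-definite element of $\Lambda^\vee$ has non-negative coordinates. Put $q_j=e(\nu_jz)$, and order the basis so that
$$\dlog q:=\dlog q_1\wedge\dots\wedge\dlog q_m=(2i\pi)^mdz.$$

We recall the consequences of Mumford's construction that we need (see \cite{Rapoport}, [\cite{FC}, Chapters III--V], and \cite{Lan} for the comparison with the analytic theory). There is a semi-abelian scheme over $\zz[[q_1,\dots,q_m]]$ which is abelian away from $q_1\cdots q_m=0$. Its completion along $(q_1,\dots,q_m)$ is that of a split torus $\mathbb T$ with cocharacter group $L_\infty$. It acquires a level $\Gamma$ structure over a cyclotomic field. This gives a morphism from the open polydisc of radius $1$ to $\overline X^{\mathrm{an}}$, which sends $0$ to $x_0$ and is a local isomorphism there. The punctured polydisc $\mathbb D=\{0<|q_j|<1\}$ maps to $X^{\mathrm{an}}$. Let $\omega_{\mathrm{can}}$ be the exterior product of the logarithmic derivatives of a basis of characters of $\mathbb T$. The algebraic section of $\omega^\kappa\otimes\Omega^m$ attached to a modular form $f$ pulls back to
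$$\Bigl(\sum_\nu a_f(\nu)q^\nu\Bigr)\,\omega_{\mathrm{can}}^\kappa\otimes\dlog q,$$
where the $a_f(\nu)$ are the Fourier coefficients of $f$.

\begin{lemma}\label{tate}
On $\mathbb D$ we have $h=\ell\otimes\omega_{\mathrm{can}}^\kappa$.
\end{lemma}

\begin{proof}
This may be checked on fibres. A fibre $A_q$ contains as an open subgroup the affinoid torus $\mathbb T_1\subset\mathbb T^{\mathrm{an}}$, on which all characters have absolute value $1$. A class in $H^1(A_q,\zz_p)$ is a functional on the Tate module of $A_q$. Its restriction to the Tate module $L_\infty\otimes\zz_p$ of $\mathbb T$ is a $\zz_p$-linear combination $\lambda$ of characters of $\mathbb T$, and the restriction of the class to $\mathbb T_1$ is the Kummer class of $\lambda$. By (a), the image of the class under (b) restricts to $\dlog\lambda$ on $\mathbb T_1$. An invariant differential on $A_q$ is determined by its restriction to $\mathbb T_1$. The lemma follows on taking exterior and tensor powers.
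\end{proof}

Write the pull-back of $\HT(\xi)$ to $\mathbb D$ as $(\sum_{\nu\in\Lambda^\vee}a(\nu)q^\nu)\,\omega_{\mathrm{can}}^\kappa\otimes\dlog q$. By Lemma \ref{tate}, the form $\sum a(\nu)q^\nu\dlog q$ is the image under (a) of the class $\ell(\xi)\in H^m(\mathbb D,\zz_p)$.

\subsubsection{Integrality on tori}

For $\rho\in p^\qq$ with $\rho<1$, let $\TT_\rho\subset\mathbb D$ be the affinoid torus $|q_1|=\dots=|q_m|=\rho$.

\begin{lemma}\label{torus}
The image in $\Omega^m(\TT_\rho)$ of any class in $H^m(\TT_\rho,\zz_p)$ has the form $\phi\dlog q$, with $|\phi|\leq1$ on $\TT_\rho$.
\end{lemma}

\begin{proof}
Rescale the $q_j$ to coordinates $t_j$ of absolute value $1$. Put
$$R^+=\oo_{\cc_p}\langle t_1^{\pm1},\dots,t_m^{\pm1}\rangle,\qquad R_\infty^+=\oo_{\cc_p}\langle t_1^{\pm1/p^\infty},\dots,t_m^{\pm1/p^\infty}\rangle.$$
The map in question factors through $H^m(\TT_\rho,\widehat\oo^+)$. This group is almost isomorphic to $H^m_{\mathrm{cont}}(\zz_p^m,R_\infty^+)$ [\cite{Scholze}, Lemmas 4.10 and 5.5]. Since the degree is maximal, the latter is the module of coinvariants of $R_\infty^+$. The monomials with a non-integral exponent contribute a summand killed by $e^{2i\pi/p}-1$. The other monomials contribute a free $R^+$-module with basis $\{t_1,\dots,t_m\}$, and this symbol maps to $\dlog q$. Thus $\epsilon\phi\in R^+$ for every $\epsilon$ with $|\epsilon|<1$, and so $|\phi|\leq1$.
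\end{proof}

Let $|\nu|$ be the sum of the coordinates of $\nu$. Applying Lemma \ref{torus} to $\ell(\xi)$ gives
\begin{equation}\label{cauchy}
|a(\nu)|\,\rho^{|\nu|}\leq1\qquad\text{for all }\nu\text{ and all }\rho<1.
\end{equation}
Letting $\rho$ tend to $1$, we obtain $|a(\nu)|\leq1$.

\subsubsection{The constant term}

Fix $r\geq1$. Let $S$ be the complement of the boundary in the henselisation of $\overline X$ at $x_0$, and let $q'_1,\dots,q'_m$ be algebraic equations for the boundary components. The monodromy over $S$ acts through the translations, so $\ell$ defines a map of local systems $V_\zz/p^r\to\zz/p^r$ on $S$. The group $H^m(S,\zz/p^r)$ is free of rank one with basis $\{q'_1,\dots,q'_m\}$. Comparison with a complex analytic neighbourhood of $x_0$ shows that
$$\ell(\xi)=b(\xi)\,\{q'_1,\dots,q'_m\}\quad\text{in }H^m(S,\zz/p^r).$$
This equality already holds on the complement of the boundary in some \'etale neighbourhood of $x_0$. Such a neighbourhood has a section over a small rigid polydisc, and on a smaller polydisc each unit $q'_j/q_j$ is a $p^r$-th power. Therefore, for small $\rho$, the class $\ell(\xi)-b(\xi)\{q_1,\dots,q_m\}$ is divisible by $p^r$ in $H^m(\TT_\rho,\zz_p)$. Lemma \ref{torus} gives $a(0)\equiv b(\xi)\bmod p^r$. As $r$ is arbitrary, $a(0)=b(\xi)$.

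\subsubsection{Algebraicity and proof of Theorem \ref{lower}}

The Kodaira--Spencer isomorphism identifies $\omega^\kappa\otimes\Omega^m$ with $\omega^k$, which extends to a line bundle on the minimal compactification of $X$. This compactification is normal and projective. If $m>1$, its boundary has codimension at least $2$, so $\HT(\xi)$ extends by the rigid analytic Riemann extension theorem \cite{Lutke}. If $m=1$, letting $\rho$ tend to $0$ in \eqref{cauchy} shows that $\HT(\xi)$ is holomorphic at $\infty$, and by (i) the same holds at every cusp. In both cases rigid GAGA shows that $\HT(\xi)$ is a classical modular form. Its Fourier coefficients are the $a(\nu)$. This completes the proof of Proposition \ref{propHT}.

\begin{proof}[Proof of Theorem \ref{lower}]
By Proposition \ref{propHT} (iii), it is enough to show in each case that $\HT[E]=E$. In case (i) we take $V_\zz=\Hom(M',\zz)$.

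In case (i), apply parts (i) and (ii) of Proposition \ref{propHT} to the translates of $E$ by $\SL_2(F)$. They show that $\HT[E]-E$ has constant term zero at every cusp, and that $T_\varpi$ acts on it by $1+\N\varpi^{k-1}$. It vanishes by Lemma \ref{hecke}.

In case (ii), $\HT[E_k^{(n)}]$ is a Hecke eigenform with constant term $1$. By a theorem of Elstrodt \cite{Elstrodt} (see also \cite{Freitag}), the only such form of weight $k>n+1$ is $E^{(n)}_k$.
\end{proof}

\section{Smoothing the Eisenstein class}\label{secsmooth}

In this section $n=1$ and $V_\zz=\Hom(M,\zz)$. In section \ref{secsetup} we attach Eisenstein series to functions on $F^2$ and recall the polylogarithm. In section \ref{secident} we identify the smoothed Eisenstein classes with polylogarithmic classes, which are integral. In section \ref{seccong} we show that they come from congruence quotients modulo the smoothing factor. In section \ref{secremove} we remove this factor and prove Theorems \ref{upper} and \ref{main}.

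\subsection{Geometric setup}\label{secsetup}

Throughout this section, $dz$ and covolumes in $F\otimes\rr$ are normalised by $\covol(\gd^{-1})=1$. A \emph{Schwartz function} on $F$ or $F^2$ is a function which is supported on a lattice and periodic under a lattice. We write $h\varphi=\varphi\circ h^{-1}$, and $\GL_2(F)^+$ for the group of matrices with totally positive determinant. The letter $U$ denotes a subgroup of finite index of the totally positive units which fixes the functions under consideration.

For Schwartz functions $\psi$ on $F$ and $\varphi$ on $F^2$, put
$$\zeta_U(\psi)=\sum_{y\gg0,\ y\bmod U}\psi(y)\N(y)^{k-1-s}\Big|_{s=0},\qquad
\tilde\varphi(u,y)=\frac1{\covol(L_1)}\sum_{x\in F/L_1}\varphi(x,y)e(-ux),$$
where $L_1$ is any sufficiently small lattice. Put $\bar\varphi(y)=\tilde\varphi(0,y)$ and
$$E_\varphi(z)=\zeta_U(\bar\varphi)+\sum_{uy\gg0,\ (u,y)\bmod U}\tilde\varphi(u,y)\sgn(\N y)\N(y)^{k-1}e(uyz),$$
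where $\varepsilon\in U$ acts by $(u,y)\mapsto(\varepsilon^{-1}u,\varepsilon y)$. By the Lipschitz formula and Hecke's functional equation, $E_\varphi$ is a constant multiple of the convergent series
$$\sum_{\mu\neq0,\ \mu\bmod U}\hat\varphi(\mu)\N(\mu_1z+\mu_2)^{-k},$$
where $\hat\varphi$ is the Fourier transform and the constant depends only on $F$ and $k$ (compare [\cite{DR}, \S6]). Thus $E_\varphi$ is an Eisenstein series, and
\begin{equation}\label{equiv}
h[E_\varphi]=[E_{h\varphi}]\qquad\text{for }h\in\GL_2(F)^+.
\end{equation}
A scalar $\beta$ acts on these classes by $\N\beta^{k-2}$. The functional equation also shows that $\zeta_U(\psi)$ is unchanged if we sum $\psi(y)\sgn(\N y)\N(y)^{k-1}|\N y|^{-s}$ over any other orthant.

For a fractional ideal $\ga$, let $\chi_\ga$ be the $\gf\ga$-periodic function supported on $\ga$ which equals $\chi(y\ga^{-1})\sgn(\N y)^k$ for $y\in\ga\smallsetminus 0$. The function
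$$\varphi_\ga(x,y)=\mathbf 1_{\ga\gd^{-1}}(x)\chi_\ga(y)$$
is invariant under $\Gamma_1(\gf)$, and $\tilde\varphi_\ga(u,y)=\N\ga^{-1}\mathbf 1_{\ga^{-1}}(u)\chi_\ga(y)$. Substituting $\gb=y\ga^{-1}$, and using the statement on orthants for the constant term, we find
\begin{equation}\label{decomp}
[\oo^\times:U]\,G_\chi=\sum_\ga\N\ga^{2-k}E_{\varphi_\ga}.
\end{equation}
Here $\ga$ runs over the ideal classes, and each term depends only on the class of $\ga$.

We next recall the topological polylogarithm of \cite{BKL}, which is an integral version of Nori's Eisenstein class \cite{Nori}. Let $L'$ be an oriented lattice of rank $r$, let $T=L'_\rr/L'$, and let $G$ be a group acting on $L'$ and preserving the orientation. There is a $G$-equivariant local system $\Log$ on $T$, associated with the module $\zz_p[[L'_p]]$. Its fibre at a torsion point $t$ is the module of $\zz_p$-valued measures on $t+L'_p$. If $t$ has order prime to $p$, this fibre contains the Dirac measure $\delta_0$. Fix an integer $c>1$ prime to $p$. The following facts are proved in \cite{BKL}.
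\begin{itemize}
\item[(P1)] $H^j(T,\Log)$ vanishes for $j\neq r$, and equals $\zz_p$ for $j=r$.
\item[(P2)] Let $\alpha=\sum_a\alpha_a[a]$ be a $G$-invariant $0$-cycle of degree zero supported on the $c$-torsion subgroup $T[c]$. There is a unique class $\pol_\alpha\in H^{r-1}_G(T\smallsetminus T[c],\Log)$ whose residue at each $a\in T[c]$ is $\alpha_a\delta_0$.
\item[(P3)] Let $L'$ be a fractional ideal of $F$ and $\alpha=c^d[0]-T[c]$. Let $t\neq0$ be a torsion point of order prime to $c$ which is fixed by $U$, and let $[U]\in H_{d-1}(U,\zz)$ be the fundamental class. Then
$$\langle t^*\pol_\alpha,[U]\otimes\N(y)^{k-1}\rangle=\pm\,\zeta_U\bigl(c^d\mathbf 1_{t+L'}-\mathbf 1_{t+c^{-1}L'}\bigr),$$
with a sign depending only on orientation conventions.
\end{itemize}
Statement (P3) is the interpolation formula by which \cite{BKL} constructs $p$-adic $L$-functions. It is written there for $t=1$, and the general case follows on dividing by a totally positive representative of $t$.

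\begin{definition}
A Schwartz function $\varphi$ on $F^2$ is admissible if $\varphi(0)=0$, and if $\varphi$ is supported on an $\oo$-lattice and periodic under an $\oo$-lattice $L'$ which both agree with $L$ at the primes dividing $c$. Its smoothing is
$$\varphi^{\sm}=c^{2d}\varphi-\sum_{a\in c^{-1}L'/L'}\varphi(\,\cdot+a).$$
\end{definition}

An admissible $\varphi$ is a function on $T=L'_\rr/L'$ whose support is finite and disjoint from $T[c]$. Take $\alpha=c^{2d}[0]-T[c]$, and let $\Gamma$ be a congruence subgroup fixing $\varphi$ and $L'$. We restrict $\pol_\alpha$ to the support of $\varphi$, integrate the polynomials of $M$ against the resulting measures, and sum over the support with the weights $\varphi(t)$. This gives
$$Z(\varphi)\in H^{2d-1}(U\times\Gamma,V\otimes\cc_p),\qquad \theta(\varphi)=Z(\varphi)\cap[U]\in H^d(\Gamma,V\otimes\cc_p).$$
By the uniqueness in (P2), $\pol_\alpha$ is compatible with push-forward along isogenies of degree prime to $c$. Hence $\theta(\varphi)$ does not depend on $L'$ and is linear in $\varphi$. For the same reason, $\theta(h\varphi)=h\theta(\varphi)$ whenever $h\in\GL_2(F)^+$ preserves the localisation of $L$ at $c$.

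\subsection{Smoothed Eisenstein classes are polylogarithmic}\label{secident}

That the classes $\theta(\varphi)$ are Eisenstein is due to Graf \cite{Graf}. We need their exact normalisation, so we give a proof.

\begin{proposition}\label{ident}
For admissible $\varphi$ we have $\theta(\varphi)=\pm[E_{\varphi^{\sm}}]$, with a sign independent of $\varphi$.
\end{proposition}

\begin{proof}
Let $\varphi$ be supported on the lattice $L_0$. Choose $\varpi$ of large norm and congruent to $1$ modulo a sufficiently divisible integer. The matrices $h_i$ in $T_\varpi$ satisfy $h_i\varphi=\varphi\,\mathbf 1_{h_iL_0}$, and the $h_iL_0$ are the $\oo$-sublattices of $L_0$ with quotient $\oo/\varpi$. Hence
$$\sum_ih_i\varphi=\varphi+\N\varpi\cdot(\varphi\circ\varpi^{-1}),$$
and so $T_\varpi\theta(\varphi)=(1+\N\varpi^{k-1})\theta(\varphi)$. By Lemma \ref{hecke} it remains to compare boundary periods. The stabiliser in $\SL_2(F)$ of the localisation of $L$ at $c$ acts transitively on $\mathbb P^1(F)$, so we need only consider the cusp $\infty$. We must show that
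\begin{equation}\label{boundary}
\langle Z(\varphi),[\Lambda\times U]\otimes P_0\rangle=\pm\covol(\Lambda)\,\zeta_U\bigl(\overline{\varphi^{\sm}}\bigr),
\end{equation}
where $\Lambda\subset F$ is a lattice of translations $(x,y)\mapsto(x+\lambda y,y)$ fixing $\varphi$.

Consider first the part of $\varphi$ supported on $y\in p^r(\oo\otimes\zz_p)$. Its contribution to both sides of \eqref{boundary} tends to $0$ $p$-adically as $r\to\infty$. On the left, this holds because the measures are integral and $P_0$ is divisible by $p^r$ on its support. On the right, it holds because $\zeta_U$ is homogeneous of positive degree and, for a Schwartz function $\psi$, the functions $\psi(p^ry)\mathbf 1_{\oo\otimes\zz_p}(y)$ form a finite set.

We may therefore discard this part. Shrinking $\Lambda$ and $U$ multiplies both sides by the same index. So we may assume that $\varphi=\mathbf 1_{t+L'}$, where $L'=L_1\oplus L_2$, $t=(t_1,t_2)$ and $t_2\notin L_2$, and that $\Lambda\times U$ fixes $L'$ and $t\in T$.

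Let $T_2=(L_2)_\rr/L_2$. The fibre of $T\to T_2$ above $t_2$ avoids $T[c]$. Its equivariant cohomology is that of the group $(L_1\times\Lambda)\rtimes U$, where $L_1$ acts on polynomials by translation in $x$. We claim that in the homology of this group with coefficients in complex polynomials,
\begin{equation}\label{koszul}
[\Lambda\times U]\otimes P_0=\pm\frac{\covol(\Lambda)}{\covol(L_1)}\,[L_1\rtimes U]\otimes\N(y)^{k-1}.
\end{equation}
Indeed, the homology of $L_1\times\Lambda$ is computed $U$-equivariantly by the Koszul complex of the commuting operators $\mathbf e_\sigma=\partial/\partial x_\sigma$ and $\mathbf f_\sigma=y_\sigma\partial/\partial x_\sigma$, where $\sigma$ runs over the real places. This complex is a tensor product over $\sigma$. In each factor,
$$\partial\bigl(\mathbf e_\sigma\wedge \mathbf f_\sigma\otimes x_\sigma y_\sigma^{k-2}\bigr)=\pm\bigl(\mathbf f_\sigma\otimes y_\sigma^{k-2}-\mathbf e_\sigma\otimes y_\sigma^{k-1}\bigr).$$
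All three terms have the same weight under $U$, and the product of these weights over $\sigma$ is trivial. Thus $\bigwedge_\sigma\mathbf f_\sigma\otimes P_0$ and $\bigwedge_\sigma\mathbf e_\sigma\otimes\N(y)^{k-1}$ differ by the boundary of a $U$-invariant chain. Taking the product with $[U]$ gives \eqref{koszul}.

Pairing $\pol_\alpha$ with $[L_1\rtimes U]\otimes\N(y)^{k-1}$ amounts to integrating $\pol_\alpha$ along the fibres of $T\to T_2$, restricting to $t_2$, and pairing with $[U]\otimes\N(y)^{k-1}$. The fibre integral has residue $c^d(c^d[0]-T_2[c])$, so by (P2) it is the polylogarithm of this cycle. Finally,
$$\overline{\varphi^{\sm}}=\frac{c^d}{\covol(L_1)}\bigl(c^d\mathbf 1_{t_2+L_2}-\mathbf 1_{t_2+c^{-1}L_2}\bigr).$$
Formula \eqref{boundary} now follows from \eqref{koszul} and (P3).
\end{proof}

\subsection{Smoothed Eisenstein classes and congruence quotients}\label{seccong}

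Let $R$ be the ring of integers of $\qq_p(\chi)$ and $V_R=V_\zz\otimes R$. Denote by $G^\flat$, $\varphi^\flat_\ga$ and $\LL^\flat$ the objects attached to $\chi$ regarded as a character modulo $p\gf$. The quotient $\LL^\flat/\LL=\prod_{\gp\mid p}(1-\chi(\gp)\N\gp^{k-1})$ is a unit of $R$. The functions $\varphi_\ga^\flat$ are invariant under
$$\Gamma^\flat=\{\gamma\in\Gamma_1(\gf)\mid\gamma_{21}\in p\gf\gd\}.$$
Put $N_1=2p\,\N\gf$, and let $K$ be the closure of $\Gamma^\flat$ in $\prod_{l\mid N_1}\SL(L\otimes\zz_l)$. Choose $c>1$ with $c\equiv1\bmod N_1$, choose the representatives $\ga$ prime to $cN_1$, and put
$$w=c^{dk}-1.$$

\begin{proposition}\label{cong}
There is a class $\xi\in H^d(\Gamma^\flat,V_R)$ with rational image $w[G^\flat]$ whose reduction modulo $w$ lies in the image of $H^d_{\mathrm{cont}}(K,V_R/w)$.
\end{proposition}

\begin{proof}
We first construct $\xi$. The function $\varphi=\varphi^\flat_\ga$ is admissible, with period lattice $L'=N_1\ga L$. Let $Y\subset T$ be its support. Multiplication by $c$ fixes $Y$ pointwise. The element $-1$ acts freely on $Y$, because $y$ is prime to $p$ on $Y$. We have $\varphi^{\sm}=c^{2d}\varphi-\varphi(c\,\cdot)$, so Proposition \ref{ident} and \eqref{equiv} give
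$$\theta(\varphi)=\pm c^{-d(k-2)}\,w\,[E_\varphi].$$

Let $G=\oo^\times\times\Gamma^\flat$ and $U_0=\oo^\times/\pm1$. A unit $\varepsilon$ acts on $\varphi$ and on $M$ by the same sign $\N(\varepsilon)^k$. The polynomials of $M$ take values in $\zz_p$ on $t+L'_p$ for $t\in Y$. Integration with the weights $\varphi(t)$ is therefore a $G$-equivariant map from the fibres of $\Log$ over $Y$ to $V_R$, where $\oo^\times$ acts trivially on $V_R$. As $-1$ acts freely on $Y$, we may sum over $Y/\pm1$ instead of $Y$. This gives an integral class
$$Z'(\varphi)\in H^{2d-1}(U_0\times\Gamma^\flat,V_R)$$
whose rational restriction to $U\times\Gamma^\flat$ is $Z(\varphi)/2$. Hence $Z'(\varphi)\cap[U_0]$ has rational image $\theta(\varphi)/[\oo^\times:U]$. By \eqref{decomp}, the class
$$\xi=\pm c^{d(k-2)}\sum_\ga\N\ga^{2-k}\,Z'(\varphi_\ga^\flat)\cap[U_0]$$
has rational image $w[G^\flat]$.

We now prove the congruence property. Let $\widehat G$ be the product of $K$ and the profinite completion of $\oo^\times$. It acts on $Y$ and on $L'_p$. Put $\Pi=L'_p\rtimes\widehat G$. The equivariant cohomology of $T$ is the cohomology of $L'\rtimes G$. This group maps to $\Pi$, and $\Log$ comes from the continuous $\Pi$-module $\zz_p[[L'_p]]$. For $D=\{0\}$ or $D=T[c]$, let $H^*(\Pi,T\smallsetminus D)$ be the relative cohomology of the map of complexes
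$$C^*_{\mathrm{cont}}(\Pi,\zz_p[[L'_p]])\longrightarrow C^*_G(T\smallsetminus D,\Log).$$
The Koszul complex which proves (P1) also computes the continuous cohomology of $L'_p$. So $H^j_{\mathrm{cont}}(\Pi,\zz_p[[L'_p]])$ and $H^j_G(T,\Log)$ both vanish for $j<2d$, and both equal $\zz_p$ for $j=2d$. By the five lemma,
$$H^{2d}(\Pi,T\smallsetminus D)\simeq H^{2d}_G(T,T\smallsetminus D;\Log)=\Bigl(\bigoplus_{a\in D}\Log_a\Bigr)^G.$$
Thus every invariant cycle $\beta$ on $D$, \emph{of any degree}, defines a relative class $\pol^{\rel}_\beta$ with residues $\beta_a\delta_0$. This class is additive in $\beta$. When $\beta$ has degree zero, it is the image of $\pol_\beta$ under the connecting map $\partial$.

A point $t\in Y$ defines the $L'_p$-torsor $t+L'_p$, on which the stabiliser of $t$ in $\widehat G$ acts. So we may restrict $\pol^{\rel}_\beta$ to $Y$, integrate and sum over $Y/\pm1$ as before. We obtain classes
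$$Z^{\rel}_\beta\in H^{2d}(\widehat G/\pm1,\,G/\pm1;\,V_R)$$
in the relative cohomology of continuous and ordinary group cochains, and
$$\partial Z'(\varphi)=c^{2d}Z^{\rel}_{[0]}-Z^{\rel}_{T[c]}.$$
Multiplication by $c$ acts on $\Pi$ and on $T$. Comparing residues shows that it pulls $\pol^{\rel}_{[0]}$ back to $\pol^{\rel}_{T[c]}$, where the fibres of $\Log$ are identified by rescaling measures by $c$. It fixes $Y$, and the polynomials of $M$ have degree $d(k-2)$. Therefore $Z^{\rel}_{T[c]}=c^{-d(k-2)}Z^{\rel}_{[0]}$, and
$$\partial Z'(\varphi)=c^{-d(k-2)}\,w\,Z^{\rel}_{[0]}.$$
The reduction of $Z'(\varphi)$ modulo $w$ is thus killed by $\partial$. By the long exact sequence it comes from a continuous class of $\widehat G/\pm1$, hence from a product of finite quotients of $U_0$ and of $K$. Its cap product with $[U_0]$ then comes from $K$, as required.
\end{proof}

\subsection{Removing the smoothing factor}\label{secremove}

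Let $\tau=\mathrm{diag}(p,1)$. Since $P\circ\tau\in M$ for $P\in M$, the matrix $\tau$ preserves $V_R$. The operator $U_p$ is defined by restricting to the subgroup where $\gamma_{21}\in p^2\gf\gd$, applying $\tau$, and corestricting. It acts compatibly on the cohomology of $\Gamma^\flat$ and of $K$. In both cases the cosets for the corestriction are represented by the translations $n_\lambda$ with $\lambda\in\gd^{-1}/p\gd^{-1}$.

Put $\Lambda_p=\gd^{-1}\otimes\zz_p\subset K$. A class $\eta\in H^d_{\mathrm{cont}}(K,V_R/w)$ has a boundary period $b(\eta)\in H^d(\Lambda_p,R/w)=R/w$, obtained by restricting and applying $\ell$. It agrees with the boundary period of the pull-back of $\eta$ to $\Gamma^\flat$.

\begin{lemma}\label{contract}
If $b(\eta)=0$, then $U_p^r\eta=0$ for all large $r$.
\end{lemma}

\begin{proof}
Let $K_r\subset K$ be the subgroup where the component at $p$ satisfies $\gamma_{21}\in p^{r+1}\gf\gd$. By strong approximation, $B=\bigcap_rK_r$ is a semi-direct product $\Lambda_p\rtimes H$. Here $H$ is the product of a diagonal group at $p$ and of the component of $K$ away from $p$. The operator $U_p$ commutes with restriction to $K_r$ and to $B$, and $U_p^r$ factors through restriction to $K_r$. A continuous class which vanishes on $B$ vanishes on some $K_r$. It therefore suffices to show that a power of $U_p$ kills $\eta|_B$.

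Consider the exact sequence of $B$-modules
$$0\to\ker\ell\to V_R/w\xrightarrow{\ \ell\ }R/w\to0,$$
which is stable under $\tau$. For $P\in M$, the polynomials $P\circ\tau^r$ converge to $P(0,1)P_0$ in $M\otimes\zz_p$. So a power of $\tau$ kills $\ker\ell$, and $U_p$ is nilpotent on $H^d(B,\ker\ell)$.

For the quotient, we use the Hochschild--Serre spectral sequence with terms $H^i(H,H^j(\Lambda_p,R/w))$. The operator $U_p$ acts on $H^j(\Lambda_p,R/w)$ by $p^{d-j}$, so it is nilpotent on the terms with $j<d$. The hypothesis says that $\ell(\eta)|_B$ has zero image in the term with $j=d$. Hence a power of $U_p$ kills $\ell(\eta)|_B$, and a further power kills $\eta|_B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Let $\xi$ be as in Proposition \ref{cong}. The boundary period of $\delta\xi$ is $w\delta\LL^\flat$, which lies in $wR$. By Lemma \ref{contract}, $U_p^r(\delta\xi)$ is divisible by $w$ in $H^d(\Gamma^\flat,V_R)$ for large $r$. On the support of $\varphi_\ga^\flat$, the element $y$ generates $\ga$ at $p$. Therefore
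$$\sum_{\lambda\in\gd^{-1}/p\gd^{-1}}n_\lambda\tau\varphi^\flat_\ga=\varphi^\flat_\ga,$$
and \eqref{equiv} gives $U_p[G^\flat]=[G^\flat]$. It follows that $\delta[G^\flat]$ is $p$-integral.

It remains to return to the level $\gf$. The group $\Gamma'=\tau\Gamma^\flat\tau^{-1}$ is the subgroup of $\Gamma_1(\gf)$ where $\gamma_{12}\in p\gd^{-1}$. The function $\tau\varphi_\ga^\flat$ is the restriction of $\varphi_\ga$ to those vectors of $\ga L$ which are primitive at every $\gp\mid p$ and lie on the line $x=0$ of $\ga L/p\ga L$. The group $\Gamma'$ is the stabiliser of this line. Each vector in the support of $\varphi_\ga$ which is primitive at every $\gp\mid p$ lies on exactly one translate of this line by $\Gamma_1(\gf)$. By inclusion and exclusion,
$$\sum_{\gamma\in\Gamma_1(\gf)/\Gamma'}\gamma\tau\varphi^\flat_\ga=\sum_{\mathfrak e}\mu(\mathfrak e)\chi(\mathfrak e)\,\varphi_{\ga\mathfrak e},$$
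where $\mathfrak e$ runs over the squarefree ideals dividing $p$ and $\mu$ is the M\"obius function. Using \eqref{equiv} and \eqref{decomp}, we obtain
$$\mathrm{cores}_{\Gamma'}^{\Gamma_1(\gf)}\bigl(\tau[G^\flat]\bigr)=\prod_{\gp\mid p}\bigl(1-\chi(\gp)\N\gp^{k-2}\bigr)\,[G_\chi].$$
The product is a unit of $R$ because $k\geq3$. Both $\tau$ and corestriction preserve integral classes, so $\delta[G_\chi]$ is $p$-integral.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $M'\subset M$ be a stable lattice containing $P_0$, and let $I$ be the fractional ideal generated by the values of $[G_\chi]$ on $H_d(\Gamma_1(\gf),M')$. Let $\delta\in\qq(\chi)$. If $\delta$ and $\delta\LL$ are $p$-integral, then $\delta I$ is $p$-integral by Theorem \ref{upper}. Conversely, if $\delta I$ is $p$-integral, then the Fourier coefficients of $\delta G_\chi$ are $p$-integral by Theorem \ref{lower} (i). The coefficients at $\nu=0$ and $\nu=1$ are $\delta\LL$ and $\delta$. Every prime of $\qq(\chi)$ arises from some $p$ and some isomorphism $\cc\simeq\cc_p$, so $I=(1,\LL)$. The periods of $\mathrm{Eis}_\chi$ therefore generate $(1,\LL^{-1})$, whose inverse is the numerator of $(\LL)$.
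\end{proof}

\section{Consequences for Siegel modular groups}\label{secsiegel}

Theorem \ref{main} says that, on the line spanned by $G_\chi$, the integral structure defined by periods coincides with the one defined by Fourier coefficients. For $\Sp_{2n}(\zz)$, Theorem \ref{lower} gives one of the two inclusions, and we now make it explicit.

Let $k>n+1$ be even. The class of $E_k^{(n)}$ has degree $n(n+1)/2$, and its coefficient system $V$ has highest weight $(k-n-1,\dots,k-n-1)$. Let $r\leq n$ be odd, and let $Q$ be a positive definite half-integral matrix of size $r$ with $\det(2Q)=2$. By Siegel's formula (see \cite{Katsurada}), the Fourier coefficient of $E_k^{(n)}$ at $Q\oplus0$ is $\pm\LL_r^{-1}$, where
$$\LL_r=2^{-(r+1)/2}\,\zeta(1-k)\prod_{j=1}^{(r-1)/2}\zeta(1+2j-2k).$$
Such a $Q$ exists when $r\equiv\pm1\bmod8$: take the root lattice $A_1$ or $E_7$ and add copies of $E_8$. Theorem \ref{lower} (ii) therefore gives:

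\begin{corollary}
Let $\Delta$ be an integer such that $\Delta[E_k^{(n)}]$ lies in the image of the cohomology of $\Sp_{2n}(\zz)$ with coefficients in a stable lattice $V_\zz$ with $\ell(V_\zz)\subset\zz$. Then $\Delta$ is divisible by the denominator of every Fourier coefficient of $E^{(n)}_k$. In particular, it is divisible by the numerator of $\LL_r$ for every $r\leq n$ with $r\equiv\pm1\bmod8$.
\end{corollary}

Coefficients of even rank give further divisors. For instance, the coefficient of $E^{(2)}_{10}$ at the form $x^2+xy+y^2$ is $227244864/43867$. So the prime $43867$, which is the numerator of the Bernoulli number $B_{18}$, divides the denominator of the Eisenstein class of weight $10$ in $H^3(\Sp_4(\zz),V)$.

We have not proved the opposite inclusion for $n\geq2$. The argument of section \ref{secsmooth} starts from an integral multiple of the Eisenstein class, and the polylogarithm does not supply one in degree $n(n+1)/2$. It is natural to ask whether the denominator of $[E^{(n)}_k]$ is exactly the common denominator of the Fourier coefficients of $E^{(n)}_k$.

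\end{document}
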